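# Generic closed space curves shrink to round points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $n\ge3$ there is an open dense set of smooth closed curves in $\mathbb R^n$ whose curve shortening flow stays smooth until it shrinks to a round point. This is the analogue of Huisken's generic singularity conjecture for curves in higher codimension. The main step is an estimate for the difference of two flows that develop a line of higher multiplicity at the same spacetime point.

## 1. Introduction

Let $\mathcal I$ be the space of smooth immersions $S^1\to\mathbb R^n$, with the $C^\infty$ topology. Each $\gamma_0\in\mathcal I$ has a maximal curve shortening flow $\gamma_t=\gamma_{ss}$, $0\le t<T$. The flow *shrinks to a round point* if, for some $x$, the curves $(\gamma-x)/\sqrt{T-t}$ converge smoothly, up to reparametrization, to a once-covered circle. Let $\mathcal R\subset\mathcal I$ be the set of initial curves with this property.

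Embedded plane curves belong to $\mathcal R$, by Gage–Hamilton [GH] and Grayson [Gr]. Immersed plane curves can form cusps that survive all small planar perturbations [An2]. For $n\geq3$ the flow does not preserve embeddedness, but a folk conjecture, recorded in [Su, §1.4], says that a generic curve still belongs to $\mathcal R$.

**Previous results.** Altschuler [Al] showed that suitable blow-up sequences of space curves have planar limits, and that these are grim reapers at Type II singularities. Litzinger [Li] proved convergence to a round point under an entropy bound. The best result toward the conjecture is due to Q. Sun [Su]: curves with a one-to-one convex planar projection belong to $\mathcal R$. Hence every curve in $\mathbb R^n$ has a perturbation *in $\mathbb R^{n+2}$* that shrinks to a round point.

For embedded surfaces in $\mathbb R^3$, the proof of Huisken's conjecture [CM, CCMS, CCS, BK] relies on the avoidance principle and on multiplicity one. Both fail for space curves, where a tangent flow can be a line of higher multiplicity. Choi, Seo, Su and Zhao analyzed such lines as backward limits of ancient embedded plane flows of finite entropy [CSSZ1], and then classified those flows [CSSZ2]. We start from their decomposition of a curve into sheets and fingers, and we prove the conjecture.

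**Theorem A.** *Let $n\ge3$. Then $\mathcal R$ is open and dense in $\mathcal I$. More generally, if $P$ is a compact manifold of dimension at most $n-3$, the smooth families $P\to\mathcal I$ with image in $\mathcal R$ are open and dense among all smooth families.*

**Corollary B.** *If $n\geq4$, then for an open dense set of initial curves the flow remains embedded and shrinks to a round point.*

We also describe every first singularity, in every codimension (Theorem 3.1). Either the whole curve approaches a closed shrinker, or the singularity contains a chain of almost parallel sheets whose joints are modeled on grim reapers at all late times.

**Idea of the proof.** Fix the singular point in spacetime. We show that a non-round singularity at that point imposes at least $2n-1$ conditions on the initial curve. For a chain of $m\ge2$ sheets, $m(n-1)$ conditions come from translating the sheets separately, and one more comes from the arrival time of a joint. Moving the singular point recovers $n+1$ parameters, which leaves codimension at least $n-2$.

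The difficulty is that the joints escape to infinity in self-similar coordinates, and we have no upper bound for their curvature. Proposition 4.1 controls their effect by combining a Liouville theorem on the grim reaper with the fact that the flow does not increase the area between two curves. The argument needs neither uniqueness of the tangent line nor the absence of "hairs", which was recently proved in the plane [ASS].

## 2. Tools

We write $s$ for arclength, $H=\gamma_{ss}$, $\kappa=|H|$, and $\nabla$ for the normal connection. The *radius* of a point $z$ is $|z|$. Flows are taken up to reparametrization, and rescalings are parabolic. An *arc* is the restriction of an immersion to a parameter interval, so other arcs may cross it. An evolving arc is *proper* in an open set if its endpoints stay outside that set.

Besides Huisken's monotonicity formula [Hu], we use the following standard facts.

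**(F1) Sturm theory** [An1]. The functions $f=e\cdot\gamma$ and $f=|\gamma|^2+2t$ solve $f_t=f_{ss}$. On a closed flow, unless $f$ is constant, its critical points are nondegenerate at all times near the maximal time. They then move along finitely many smooth paths, and $f$ increases along minima and decreases along maxima.

**(F2) Avoidance of balls.** A flow that is proper in $B_r(y)$ and misses it at time $t_1$ later misses the concentric ball of radius $\sqrt{r^2-2(t-t_1)}$. Using large balls, we obtain the following consequence. If a sequence of flows is proper in balls exhausting $\mathbb R^n$, and initially lies within $o(1)$ of a line on compact sets, then it does so for any bounded time.

**(F3) Interior estimates.** A flow that is a graph of bounded slope over a parabolic cylinder satisfies scale-invariant interior estimates for all derivatives. The difference of two such graphs solves a linear parabolic system with scalar principal part. Its derivatives in a smaller cylinder are bounded by its $L^\infty_tL^1_x$ norm.

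**(F4) Pseudolocality.** For each $\theta>0$ there is $R$ with the following property. Let a flow be proper in $B_{Rr}(y)$ for $t_1\le t<t_2$. Suppose that at time $t_1$ its part in this ball is a single graph over a line through $y$, with height at most $r/R$ and slope at most $1/R$. Then for $t<\min(t_2,t_1+r^2)$ its part in $B_r(y)$ is a single graph with height at most $\theta r$ and slope at most $\theta$. This is the local form of [INS, Theorem 1.5]. It follows for immersed flows from White's regularity theorem [Wh] and the localized monotonicity formula [Ec, Proposition 4.17].

**(F5) Shrinkers** [AL]. A complete solution of $H=-z^\perp/2$ is planar. It is a line through the origin or has $\kappa=ce^{|z|^2/4}$ with $c>0$. We call the closed solutions, including multiple covers, *closed shrinkers*. Up to $O(n)$, only finitely many satisfy a given total curvature bound. Apart from the embedded circle, they wind at least twice around the origin and have total curvature at least $4\pi$.

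**(F6) Convex ancient flows** [BLT]. A noncompact, nonflat, convex ancient flow in the plane is a grim reaper.

A *Jacobi field* is a normal field solving the linearized flow
$$\nabla_tV=\nabla_s^2V+\langle V,H\rangle H.$$
An example is $V=H$. We write $\|V\|_1=\int|V|\,ds$.

**Lemma 2.1.** *On a closed flow, $\|V(t)\|_1$ is nonincreasing. In particular, so is the total curvature. At any fixed time, the values of Jacobi fields with smooth initial data are $C^0$-dense among normal fields.*

*Proof.* We have $(\partial_t-\partial_s^2)|V|\le\kappa^2|V|$ weakly, and $\partial_t\,ds=-\kappa^2ds$. This proves the first claim.

If a measure annihilates all the values in the last claim, solve the adjoint equation backward from that measure. The solution vanishes at the initial time. By backward uniqueness [LM] it vanishes identically, so the measure is zero. ∎

This density argument is familiar from work of Herrero–Velázquez, Sun–Xue and Székelyhidi; see the account in [DHS].

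We use the *ramps* of Altschuler–Grayson [AG]. For a smooth map $g:\mathbb R/\mathbb Z\to\mathbb R^n$ and $b>0$, the ramp $g^b(u)=(g(u),bu)$ is a closed immersed curve in $\mathbb R^n\times(\mathbb R/b\mathbb Z)$. Its flow $S_tg^b$ exists for all time. Indeed, the last component $\zeta$ of the unit tangent is positive and solves $\zeta_t=\zeta_{ss}+\kappa^2\zeta$, so $\max\kappa/\zeta$ does not increase.

The idea of controlling the area between ramps appears in Perelman [Pe].

**Lemma 2.2.** *On $[t_0,t_1]$, let $\gamma$ be a closed flow, and let $\Gamma$ be a smooth family of closed immersed curves with normal velocity $H+f$. Let $h(u,p)$ be a smooth homotopy between $\gamma(t_0)$ and $\Gamma(t_0)$. For every $1$-form $\alpha$ with $|d\alpha|\le1$,*
$$\Big|\int_{\Gamma(t_1)}\alpha-\int_{\gamma(t_1)}\alpha\Big|\le\iint|\partial_uh\wedge\partial_ph|\,du\,dp+\iint|f|\,ds\,dt .$$

*Proof.* Join $\Gamma(t_1)^b$ to $\gamma(t_1)^b$ by the three paths
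$$t\mapsto S_{t_1-t}\Gamma(t)^b,\qquad p\mapsto S_{t_1-t_0}h(\cdot,p)^b,\qquad t\mapsto S_{t_1-t}\gamma(t)^b .$$
Their normal variations are values of Jacobi fields. By Lemma 2.1, the area swept out is at most the integral of the initial $L^1$ norms of these fields. As $b\to0$, the three contributions to this bound tend to $\iint|f|$, the area of $h$, and $0$. Apply Stokes' theorem. ∎

The next estimate is modeled on one for the Navier–Stokes equations [FGT].

**Lemma 2.3.** *If a closed flow, or the flow of a ramp, has length $L(t)\ge1/M$ on $[t_1,t_2]$, then*
$$\int_{t_1}^{t_2}\max\kappa\,dt\le5\big(L(t_1)-L(t_2)\big)+5M(t_2-t_1)+1/M .$$

*Proof.* Put $Q=\max\kappa$, $Y=M+\int\kappa^2$ and $F=\int|\nabla_sH|^2$. Then $Q^2\le Y^2+2\sqrt{YF}$, and
$$Y'=-2F+\int\kappa^4\le-2F+Q^2Y\le-F+2Y^3.$$
Hence $Q\le3Y+F/Y^2\le5Y+(1/Y)'$. Integrate, using $L'=M-Y$. ∎

**Lemma 2.4.** *Let $V$ be an ancient Jacobi field on a unit-speed grim reaper in $\mathbb R^n$. If $|V|\le C/(1+|s|)$, where $s$ is arclength from the tip, then $V$ is a constant multiple of $H$.*

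*Proof.* In the coordinates $(s,t)$, each component $g$ orthogonal to the plane and the component $f$ in the plane satisfy
$$g_t=g_{ss}+(\tanh s)g_s,\qquad f_t=f_{ss}+(f\tanh s)_s .$$
The maximum principle on long intervals shows that an ancient solution $g$ that decays uniformly as $|s|\to\infty$ is zero.

The functions $\operatorname{sech}s$ and $\tanh s$ are stationary solutions of the second equation. Let $A=\sup|f|$ and $\theta>0$. For large $R$, the function $\pm f-A\operatorname{sech}s-\theta\tanh s$ is nonpositive at $s=0$ and $s=R$. Its quotient by $\operatorname{sech}s$ is a bounded ancient solution on $[0,R]$ of an equation without zeroth-order term, and so is nonpositive. Letting $\theta\to0$ and using symmetry gives $|f|\le A\operatorname{sech}s$.

Thus $\int f\,ds$ is constant in time. Subtract a multiple of $\operatorname{sech}s$ to make it zero. Then $\int_{-\infty}^sf$ solves the first equation and decays uniformly, so it vanishes. ∎

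## 3. The structure of a singularity

Let $\gamma$ be a closed flow in $\mathbb R^n$, $n\ge2$, with maximal time $0$. Assume that $(0,0)$ is a *singular point*, that is, a limit of points of the flow at which $\kappa\to\infty$. Put
$$\bar\gamma(\tau)=\gamma(t)/\sqrt{-t},\qquad \tau=-\log(-t),\qquad d(z,t)=|z|+\sqrt{-t}.$$

Suppose that the critical points of $|\gamma|^2$ are nondegenerate for $t$ near $0$. We adapt the terminology of [CSSZ1].

- A *knuckle* is a path of local minima whose radius tends to $0$. A *tip* is such a path of local maxima.
- A *leg* is the closed arc from a knuckle to an adjacent local maximum. The radius is strictly monotone along it.
- The two legs at a knuckle form a *sheet*. The two legs at a tip form a *finger*. A leg that does not end at a tip is a *tail*.
- A *chain* is a maximal union of sheets joined at tips that contains at least one tip. It either has two tails or is the whole curve.

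By (F1), knuckles have radius at most $\sqrt{-2t}$. Local maxima have decreasing radius, which is at least $\sqrt{-2t}$.

For a given tip, let $\xi(t)$ be its radius, $t(r)$ the time at which $\xi=r$, and $\lambda(r)$ the reciprocal of its curvature at that time.

A chain is *$\varepsilon$-regular* if, for $t\in[-1,0)$, the critical points of $|\gamma|^2$ are nondegenerate and the following hold.

**(R1)** Each tip satisfies $\lambda(\xi)\le\varepsilon\sqrt{-t}\le\varepsilon^2\xi$. Each tail reaches radius $1/\varepsilon$.

**(R2)** Rescale by $1/\lambda(\xi)$ about a tip $(z,t)$. For arclength and time in $[-1/\varepsilon,1/\varepsilon]$, the result is $\varepsilon$-close in $C^{\lfloor1/\varepsilon\rfloor}$ to a unit-speed grim reaper with tip at the spacetime origin, moving in the direction $-z/|z|$. The part of the finger of radius at least $\xi/2$ has total curvature at most $\pi+\varepsilon$.

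**(R3)** For each $r\in(0,1]$ there is a line through the origin, and each leg is assigned one of its two rays. The legs of a finger have the same ray, and the legs of a sheet have opposite rays. A point of a leg with $\varepsilon r\le d\le r$ is within $\varepsilon d$ of its ray. Its tangent makes an angle at most $\varepsilon$ with the ray, unless the point is within arclength $\lambda(\xi)/\varepsilon$ of a tip.

These properties are preserved by dilations with factor at least $1$. From (R2),
$$t'(r)=-(1+O(\varepsilon))\lambda(r),\qquad\lambda'(r)=O(\varepsilon).\tag{3.1}$$

**Theorem 3.1.** *One of the following holds.*

*(a) There is a closed shrinker $\Sigma$ such that $\bar\gamma(\tau)$ approaches the orbit $O(n)\Sigma$ smoothly as $\tau\to\infty$.*

*(b) The flow has a chain with $m\ge2$ sheets. For every $\varepsilon>0$, this chain is $\varepsilon$-regular after any sufficiently large dilation.*

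*Proof.* Steps 1 and 2 follow the method of [CSSZ1, §3].

**Step 1: the alternative.** By the monotonicity formula there are times $\tau_j\in[j,j+1]$ at which
$$\int_{\bar\gamma(\tau_j)}|H+z^\perp/2|^2e^{-|z|^2/4}\,ds\to0.$$
Parametrize these curves periodically by arclength, starting from points in a bounded set. They subconverge in $C^{1,1/4}_{\rm loc}$ to a complete shrinker. If it is not a line, its curvature is bounded below. The total curvature bound then bounds the lengths, so the entire curves subconverge to a closed shrinker $\Sigma$.

Suppose that this happens along some subsequence. If $\bar\gamma(\tau_j)$ is close to $O(n)\Sigma$, continuous dependence keeps the flow close for the next two units of time. For large $j$, the curve $\bar\gamma(\tau_{j+1})$ is then within $o(1)$ of a closed shrinker, which lies in the same orbit by (F5). Induction and (F3) give (a).

Assume from now on that all the limits are lines. Then $|\gamma|^2+2t$ is not constant, and (F1) applies.

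**Step 2: sheets.** At the times $\tau_j$, each rescaled sheet subconverges to a single line, and its endpoints tend to infinity. Now rescale $\gamma$ by $1/r_k$, where $r_k\to0$ is arbitrary. The radii of the endpoints decrease in time. Hence, on compact intervals of negative times, each sheet is proper in balls exhausting $\mathbb R^n$.

Apply (F4), starting from suitable times $\tau_j$, and then (F3). Along a subsequence, each sheet converges smoothly on compact subsets of $\{t<0\}$ to a static line through the origin.

If neither endpoint of a sheet is a tip, this argument works up to time $0$ and bounds its curvature near $(0,0)$. Arcs outside the sheets stay away from the origin. Since $(0,0)$ is singular, there is a chain.

**Step 3: fingers.** The two legs of a finger converge to rays. Suppose that the rays are different. Apply (F4) to the finger in a small ball that meets only one ray, starting at a fixed time close to $0$. The finger then meets this ball up to time $0$, although its tip tends to the origin. This is impossible.

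So all sheets of the chain have the same limit line. The two legs of one sheet cannot form a finger, so $m\ge2$.

Next apply (F2) and (F4) to each leg from time $-\theta^2$, with $\theta$ arbitrarily small. We obtain the following, uniformly up to time $0$.

> $(\ast)$ On compact sets, each leg lies within $o(1)$ of its ray. At radii bounded away from $0$ and from the radius of its outer endpoint, its tangent converges to the direction of the ray and its curvature tends to $0$.

**Step 4: total curvature.** Fix a finger, and let $F(t)$ be its part of radius at least $\xi(t)/2$. We claim that
$$\limsup_{t\to0}\int_{F(t)}\kappa\,ds\le\pi.\tag{3.2}$$
Take $t_k\to0$. By $(\ast)$ we may assume that $F(t_k)$ lies in a cone of angle $o(1)$ about a unit vector $a$.

Let $e$ be a generic unit vector with $e\cdot a>0$. Along a path of local minima of $e\cdot\gamma$, a positive value stays bounded away from zero. Since the finger collapses to the origin, $F(t_k)$ contains no local minimum of $e\cdot\gamma$ for large $k$. It therefore contains at most one critical point. The same holds for $-e$.

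By Crofton's formula, the total curvature of an arc is $\pi$ times the average over $e$ of the number of critical points of $e\cdot\gamma$. This number is bounded by its value on the whole curve at a fixed earlier time, which is integrable in $e$. Fatou's lemma gives (3.2).

**Step 5: blow-ups with controlled past.** Let $Q(t)=\max_{F(t)}\kappa$. The finger turns around in a tube of radius $o(\xi)$, so $Q\xi\to\infty$. By $(\ast)$, the maximum is attained at radius at least $3\xi/4$. Hence $Q'\le Q^3$ almost everywhere at late times.

Call a sequence $t_k\to0$ *controlled* if, for each $A$, the ratio $Q(t)/Q(t_k)$ is bounded on $[t_k-AQ(t_k)^{-2},t_k]$, uniformly in $k$. For such a sequence, rescale by $Q(t_k)$ about a maximum point. A subsequence converges to a complete, nonflat flow of open curves on $(-\infty,1/4]$.

At each of these times, the unit tangent of $F$ traces a spherical path of length at most $\pi+o(1)$ from $a+o(1)$ to $-a+o(1)$. So the unit tangent of each limit curve moves monotonically along a half great circle from $a$ to $-a$. The limit curves are therefore planar and convex. Their plane is independent of time by the maximum principle. By (F6), the limit is a unit-speed grim reaper, and it moves in the direction $-a$.

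Centering instead at maximum points at rescaled time $1/4$ also gives a grim reaper. Each grim reaper has total curvature $\pi$, so by (3.2) they are the same one. Thus the rescaled value of $Q$ at time $1/4$ tends to $1$. Repeating the argument, we get convergence for all rescaled times. By (3.2), the rest of $F(t_k)$, outside a large neighborhood of the tip of this grim reaper, has arbitrarily small total curvature.

**Step 6: every sequence is controlled.** Suppose that the condition fails for some $A$. Rescale by $Q(t_k)$ about the tip at time $t_k$, and let $a$ be the limit of the radial direction there. Choose $t_k'\in[-A-1,0]$ to maximize $(t+A+1)Q(t)^2$ in the rescaled flow. Along a subsequence the maximum tends to infinity. Hence $Q(t_k')\to\infty$, and the corresponding original times form a controlled sequence.

Apply Step 5 and $(\ast)$ at time $t_k'$. On compact sets, apart from an arc of length $o(1)$ around its tip, the finger consists of at most two arcs whose tangents converge to $\pm a$. Along a subsequence there are two possibilities.

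- The finger lies within $o(1)$ of a single line parallel to $a$. By (F2), it does so up to time $0$.
- The finger converges in $C^1_{\rm loc}$ to two distinct lines parallel to $a$. By (F4), it remains a union of two graphs for a time depending only on their separation. By (F2) and (F3), these graphs converge to the same two lines. After finitely many repetitions we reach time $0$.

At time $0$, however, the finger passes through the new origin with tangent asymptotically perpendicular to $a$, and with curvature at most $1$ nearby. This contradicts both possibilities.

Thus Step 5 applies to every sequence. The radius has a local maximum near the tip of the limit grim reaper, and this must be the tip of the finger. This proves (R2). Convergence for all rescaled times gives $\lambda(\xi)/\sqrt{-t}\to0$, which with Step 2 proves (R1). Finally, (R3) follows from Step 2, $(\ast)$ and the last sentence of Step 5. ∎

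## 4. Two chains with the same singular point

Let $\gamma$ and $\tilde\gamma$ have $\varepsilon$-regular chains at $(0,0)$ with $m$ sheets each, either both with tails or both without. Label them consecutively, so that sheets, legs and tips correspond. A tilde denotes a quantity belonging to $\tilde\gamma$.

For a point $(z,t)$ on a leg of either chain, let $v$ be the distance from $z$ to the corresponding leg of the other chain at time $t$. Define a local scale $\rho$ by $\rho=d$ on tails, and on fingers by
$$\rho=\min\big\{d,\ (\xi-|z|)_++\lambda(\xi),\ (\tilde\xi-|z|)_++\tilde\lambda(\tilde\xi)\big\}.$$
For each pair of corresponding tips, let $c(r)=\tilde t(r)-t(r)$ be the difference of their arrival times at radius $r$. Put
$$N(a,b)=\max\Big\{\sup_{a<d\le b}\frac{\rho\min(v,\rho)}{d^{3/2}},\ \sup_{a<r\le b}\frac{|c(r)|}{r^{3/2}}\Big\},$$
where all legs and tips are included. This is finite, because $\rho\le d$ and $|c(r)|\le r^2$.

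**Proposition 4.1.** *There is $\varepsilon_0=\varepsilon_0(n,m)>0$, which may be taken arbitrarily small, such that any two such $\varepsilon_0$-regular chains satisfy*
$$N(0,\tfrac1{10})=N(\varepsilon_0,\tfrac1{10}).$$

*Proof.* Suppose that this fails for pairs with $\varepsilon_k\to0$. Choose a scale at most $\varepsilon_k$ at which half the supremum is reached, and rescale it to $1$. We get $\delta=\delta_k\in(0,2]$ and $R_k\to\infty$ with
$$\rho\min(v,\rho)\le\delta d^{3/2},\qquad|c(r)|\le\delta r^{3/2}\qquad(d,r\le R_k),\tag{4.1}$$
and
$$|c(1)|\ge\delta/2\ \text{ for some tip,}\quad\text{or}\quad\rho\min(v,\rho)\ge\delta/2\ \text{ at a point with }d=1.\tag{4.2}$$
We will show that both quantities in (4.2) are $o(\delta)$.

We suppress $k$ and pass to subsequences freely. Radii at which we make estimates lie in an arbitrary compact interval $J\subset(0,\infty)$, on which constants may depend.

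**Step 1: the two chains have the same axis, and $\delta\to0$.** By (R3), each leg converges to a ray. If two corresponding rays differed, the limit of $\rho\min(v,\rho)$ at time $-1$ would grow quadratically in the radius, contrary to (4.1). So they agree. We call their common line the *axis*.

By (R1), $c$, $\lambda$ and $\tilde\lambda$ tend to zero at bounded radii. Consider points with $d=1$ where $\rho$ stays bounded below. They lie a definite radial distance below the tips of their leg in both flows, so $v\to0$ there. Now (4.2) gives $\delta\to0$.

**Step 2: estimates on the legs.** Fix a pair of corresponding fingers, and set
$$\mu(r)=\max\{\lambda(r),\tilde\lambda(r),\sqrt\delta\}.$$
By (3.1), both $\mu$ and its Lipschitz constant tend to zero on $J$. From (R2), (R3) and (F3) we have the following for either flow.

> $(\ast\ast)$ If the tip has radius at least $\xi\in J$, consider the legs at radii in $J$ below $\xi-A\lambda(\xi)$. Their angle with the axis and their total curvature there are at most $Ce^{-A}+o(1)$.

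Indeed, the grim reaper region accounts for all but $Ce^{-A}+o(1)$ of the total curvature allowed by (R2). Below half the radius of the tip, the curvature tends to zero.

Parametrize a leg by its radius, as $X(r,t)$ with $|X|=r$. Direct computation gives
$$X_t=|X_r|^{-2}\big(X_{rr}+r^{-1}(|X_r|^2-1)X_r\big),\qquad|X_t|\,dr\le\kappa\,ds.\tag{4.3}$$
Put $D=\tilde X-X$.

Let $K$ be a large constant, let $K\mu(r)\le\sigma\le r/10$, and let $t\ge-1$. Suppose that a tip has radius at least $r+\sigma$ at time $t$. Then its legs have $|X_r|\le2$ on the cylinder $[r-\sigma/2,r+\sigma/2]\times[t-2\sigma^2,t]$, and (F3) gives $|X_t(r,t)|\le C/\sigma$.

If this holds for both tips, then $\rho\ge\sigma/2$ on the cylinder. Since $\delta\le\sigma^2/K^2$, (4.1) gives $|D|\le3v\le C\delta/\sigma$ there. Interior estimates for (4.3) yield
$$\sigma|D(r,t')|+\sigma^3|D_t(r,t')|\le C\delta\qquad(t-\sigma^2\le t'\le t),\tag{4.4}$$
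and the corresponding bounds for all derivatives. On tails, the same holds for each fixed $\sigma\le r/10$.

We now regard $\xi\in J$ as a parameter. Define
$$t_-(\xi)=\min\{t(\xi),\tilde t(\xi)\},\qquad D_\xi(r)=\tilde X(r,\tilde t(\xi))-X(r,t(\xi)).$$
Thus $D_\xi$ compares the two fingers at the times when each has its tip at radius $\xi$. The difference $D_\xi-D(\cdot,t_-)$ is, up to sign, the integral of the velocity of the later leg over a time interval of length $|c(\xi)|$. Hence, for $2K\mu(\xi)\le\sigma\le\xi/20$,
$$|D_\xi(\xi-\sigma)-D(\xi-\sigma,t_-)|\le C|c(\xi)|/\sigma,\qquad|D_\xi(\xi-\sigma)|\le C\delta/\sigma.\tag{4.5}$$

If also $\sigma\le Y\le\xi/20$, we have the sharper bound
$$\sigma|D(\xi-\sigma,t_-)|\le C\delta\Big(\frac\sigma Y+\frac1{\sigma^2}\int_\xi^{\xi+Y}\mu\,dr\Big).\tag{4.6}$$
To prove it, put $h=2\int_\xi^{\xi+Y}\mu$. If $h\ge\sigma^2$, use (4.4). Otherwise, (3.1) shows that both tips have radius at least $\xi+Y$ at time $t_--h$. At that time, (4.4) with $Y$ in place of $\sigma$ gives $|D|\le C\delta/Y$. Now integrate the bound $|D_t|\le C\delta/\sigma^3$ over the remaining time $h$.

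**Step 3: away from the tips the difference is $o(\delta)$.** On compact subsets of $\{t<0\}$, corresponding sheets are graphs $u,\tilde u$ over the axis that tend smoothly to zero. There $\rho=d$. By (4.1), $(\tilde u-u)/\delta$ subconverges to a solution $U$ of the heat equation on $\mathbb R\times(-\infty,0)$ with
$$|U(x,t)|\le C(|x|+\sqrt{-t})^{1/2}.$$
The growth bound at infinity forces $U$ to be constant, and the bound at $(0,0)$ forces $U=0$.

The bound for $D_t$ in (4.4) extends this convergence up to time $0$. Consequently $v=o(\delta)$ wherever $d\in J$ and the radius is a definite amount below both tips; on tails there is no condition on the radius. At such points with radius in $J$, we also have $D=o(\delta)$ with all derivatives.

**Step 4: near aligned tips.** Let $\xi=\xi_k\in J$ and $\mu=\mu(\xi)$. We claim that for each fixed $A$,
$$\sup_{[\xi-A\mu,\,\xi]}|D_\xi|=o(\delta/\mu).\tag{4.7}$$
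Write $\lambda,\tilde\lambda$ for their values at $\xi$, and assume by symmetry that $\tilde\lambda\le\lambda$.

*Case I: $\lambda=o(\sqrt\delta)$.* Here $\delta/\mu=\mu$. For any large $A'>A$, (4.5) gives $|D_\xi(\xi-A'\mu)|\le C\mu/A'$. By $(\ast\ast)$, both legs are asymptotically parallel to the axis outside arcs of length $o(\mu)$. So the oscillation of $D_\xi$ on $[\xi-A'\mu,\xi]$ is $o(\mu)$. Letting $A'\to\infty$ proves (4.7).

*Case II: $\delta'=\delta/\lambda^2$ is bounded.* Here $\mu$ is comparable to $\lambda$. For each fixed $Y$, (3.1) gives
$$c(\xi)-c(\xi+Y\lambda)=Y\lambda(\tilde\lambda-\lambda)+o(\lambda^2).$$
The left side is at most $C\lambda^2$ in absolute value, with $C$ independent of $Y$. Hence $\tilde\lambda/\lambda\to1$.

Rescale $\gamma$ and the shifted flow $\tilde\gamma(\cdot+c(\xi))$ by $1/\lambda$ about the tip of $\gamma(t(\xi))$. By (R2) and (4.5), they converge to unit-speed grim reapers with the same corresponding asymptotes. Their tips have the same axial coordinate at time $0$, so the limits coincide. This proves (4.7) if $\delta'$ stays bounded below.

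Suppose that $\delta'\to0$. The time shift is $O(\delta')$ in the new units. So the unshifted flow $\tilde\gamma$ is also a normal graph over $\gamma$ on compact sets, and $\rho$ is comparable to $1+|s|$ there. By (4.1) and (F3), the graph function divided by $\delta'$ subconverges smoothly to a Jacobi field bounded by $C/(1+|s|)$. By Lemma 2.4 this field is a multiple of $H$.

The time shift adds another multiple of $H$. After the shift, the maximal radii at time $0$ agree, so the sum is zero. Thus the aligned curves differ by $o(\delta')$, smoothly on compact sets. Parametrize both by $\pm\sqrt{(\xi-r)/\lambda}$, which is a smooth parameter by the Morse lemma. Then points of equal radius differ by $o(\delta')$ in the new units. This is (4.7).

**Step 5: a radius at which the area between the fingers is $o(\delta)$.** Choose $\xi_*\in[2,4]$ to maximize $\sqrt{\mu(r)}-r$, and put $\mu_*=\mu(\xi_*)$. Then $\xi_*\to2$, and
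$$\mu(\xi_*+y)\le2\mu_*+2y^2\qquad(0\le y\le1).$$
Apply (4.6) with $Y=\sigma\min\{(\sigma/\mu_*)^{1/2},\sigma^{-1/4}\}$. For small $\sigma\ge2K\mu_*$ we get
$$|D(\xi_*-\sigma,t_-)|\le\frac{C\delta}\sigma\Big(\sqrt{\mu_*/\sigma}+\sigma^{1/4}\Big).\tag{4.8}$$

Fix a small $\eta>0$. We claim that, with each leg taken at its own arrival time,
$$\int_\eta^{\xi_*}|D_{\xi_*}|\,\big(|X_r|+|\tilde X_r|\big)\,dr=o(\delta).\tag{4.9}$$
Take $A$ large and $\theta$ small. The arcs over $[\xi_*-A\mu_*,\xi_*]$ have length $O(\mu_*)$, so by (4.7) they contribute $o(\delta)$.

On the remaining range, $|X_r|,|\tilde X_r|\le2$. By (4.3), $(\ast\ast)$ and $|c(\xi_*)|\le C\delta$, replacing $D_{\xi_*}$ by $D(\cdot,t_-)$ costs at most $C\delta(e^{-A}+o(1))$. By (4.8), the range $A\mu_*\le\xi_*-r\le\theta$ then contributes at most $C\delta(A^{-1/2}+\theta^{1/4})$. By Step 3, the range $\xi_*-r\ge\theta$ contributes $o(\delta)$. Letting $A\to\infty$ and $\theta\to0$ proves (4.9).

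**Step 6: the arrival times differ by $o(\delta)$.** Put $c_*=c(\xi_*)$ and $t_*=t(\xi_*)$. Let $\hat\gamma(t)=\tilde\gamma(t+c_*)$, and use hats for its quantities. Let $t_1$ be the first time at which the tip of $\gamma$ or of $\hat\gamma$ has radius $3\eta$.

On $[\eta,2\eta]\times[t_*,t_1]$ we have $\hat X-X=o(\delta)$ with all derivatives. To see this, apply Step 3 at time $\min(t,t+c_*)$, when both unshifted tips have radius at least $3\eta$. Then use that $c_*=O(\delta)$, and that the velocities on $[\eta,2\eta]$ tend smoothly to zero.

Define a closed curve $\Gamma(t)$ by modifying this one finger of $\gamma(t)$. Beyond radius $2\eta$, replace it by the finger of $\hat\gamma(t)$. On $[\eta,2\eta]$, replace each leg by $X+\chi(r)(\hat X-X)$, where the cutoff $\chi$ increases from $0$ to $1$. Then $\Gamma$ has normal velocity $H+f$ with $\iint|f|=o(\delta)$.

By (4.9), linear interpolation in the parameter $\pm\sqrt{\xi_*-r}$ gives a smooth homotopy of area $o(\delta)$ between $\gamma(t_*)$ and $\Gamma(t_*)$.

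Let $w=X^1-X^2$ be the difference of the two legs of the finger, extended by zero beyond the tip. Apply Lemma 2.2 to the forms
$$\alpha=\big(\psi(|z|)\cdot z\big)\,d|z|,\qquad\psi\in C_c^\infty((2\eta,\infty);\mathbb R^n),\quad|\psi|\le1.$$
They satisfy $|d\alpha|\le1$. The unchanged parts of the two curves cancel, and the difference of the integrals is $\pm\int\psi\cdot(\hat w-w)\,dr$. Therefore
$$\sup_{t_*\le t\le t_1}\int_{2\eta}^\infty|\hat w-w|\,dr=o(\delta).\tag{4.10}$$

Now take any $r=r_k\in[4\eta,3/2]$ and a large fixed $A$. Set
$$G(t)=\int_{r-A\mu(r)}^\infty|w(r',t)|\,dr',$$
and define $\hat G$ in the same way. While the tip has radius in $[r,3]$, we have $G'\le-3$ almost everywhere. Indeed, by (R2) the grim reaper region contributes at most $-\pi+Ce^{-A}+o(1)$ to $G'$. By (4.3) and $(\ast\ast)$, the rest contributes at most $Ce^{-A}+o(1)$. The same holds for $\hat G$.

Suppose that $t(r)\le\hat t(r)$; the other case is symmetric. By (4.10), $\hat G(t(r))=G(t(r))+o(\delta)$. By (4.7), $\hat G(\hat t(r))=G(t(r))+o(\delta)$. Since $\hat G'\le-3$ between these two times,
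$$c(r)-c_*=\hat t(r)-t(r)=o(\delta).$$
Comparing $r$ with $4\eta$ and using (4.1), we get $|c(r)|\le(4\eta)^{3/2}\delta+o(\delta)$. As $\eta$ was arbitrary,
$$\sup_{[1/2,\,3/2]}|c|=o(\delta).\tag{4.11}$$

**Step 7: conclusion.** By (4.2) and (4.11), there is a point $(z,t)$ with $d=1$ and $\rho\min(v,\rho)\ge\delta/2$. By Step 3, $\rho\to0$ there. So the point lies on a finger, and $r=|z|\to1$ by (R1). Let $\xi$ be the smaller of the two tip radii at time $t$, so that $t=t_-(\xi)$. By symmetry, assume that it belongs to $\gamma$.

Suppose first that $r\ge\xi+\lambda(\xi)$. Then $z$ lies on $\tilde\gamma$, so $\tilde t(r)\ge t$. By (3.1),
$$c(r)\ge t(\xi)-t(r)\ge\lambda(\xi)^2/2\ge\rho^2/2\ge\delta/4,$$
contrary to (4.11).

Hence $r<\xi+\lambda(\xi)$, and $\xi\to1$. Put $\mu=\mu(\xi)$ and $\sigma=(\xi-r)_+$. Then $\sigma\to0$ and $\rho\le\sigma+\lambda(\xi)$.

If $\sigma/\mu\to\infty$, apply (4.6) with $Y=M\sigma$. It gives $\rho v\le C\delta(1/M+o(1))$ for every $M$, a contradiction.

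If $\sigma/\mu$ is bounded, return to the two cases of Step 4. In Case I, the inequality $\rho^2\ge\delta/2$ makes $\sigma$ comparable to $\mu$, so (F3) bounds the velocities at radius $r$ by $C/\mu$. In Case II, the legs and their tips move with speed at most $C/\mu$ in this region. In both cases, (4.7) and (4.11) give
$$v\le o(\delta/\mu)+C|c(\xi)|/\mu=o(\delta/\mu).$$
Since $\rho\le C\mu$, this is again a contradiction. ∎

## 5. Counting conditions on the initial curve

We first treat closed shrinkers. Let $\Sigma$ be a closed shrinker other than the embedded circle. The rescaled flow has linearization $V_\tau=\mathcal LV$ at $\Sigma$, where
$$\mathcal LV=\nabla_s^2V-\tfrac12(z\cdot z_s)\nabla_sV+\langle V,H\rangle H+\tfrac12V .$$
This operator is self-adjoint for the Gaussian measure.

It has at least $3n-3$ positive eigenvalues. In the plane of $\Sigma$, the field $H$ and the two translations give three. In each of the $n-2$ orthogonal directions, $\mathcal L$ is a periodic Sturm–Liouville operator. Its kernel contains a coordinate function of $\Sigma$, which has at least four zeros by (F5). The oscillation theorem gives three positive eigenvalues in each such direction.

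Fix $\beta>0$ smaller than every positive eigenvalue. Call a flow *$\varepsilon$-close to $\Sigma$* if, on each interval $[\tau_1,\tau_1+1/\varepsilon]$ with $\tau_1\geq0$, its rescaling is a normal graph of $C^{\lfloor1/\varepsilon\rfloor}$ norm at most $\varepsilon$ over some rotation of $\Sigma$.

Fix a small $\eta=\eta(\Sigma)>0$. Consider two such flows, one of which is a small normal graph over the other at $\tau=0$, of size less than $\eta$. Continue this graph in time, and let $\Delta(\tau)$ be its rescaled supremum norm. If $\Delta$ reaches $\eta$, set $\Delta=\eta$ from then on.

**Lemma 5.1.** *There is $\varepsilon_\Sigma>0$ such that, for two such flows that are $\varepsilon_\Sigma$-close to $\Sigma$, the maximum of $e^{-\beta\tau}\Delta(\tau)$ is attained in $[0,1/\varepsilon_\Sigma]$.*

*Proof.* Otherwise there are pairs with $\varepsilon_k\to0$ and positive maxima at times $\tau_k\to\infty$. Then $\Delta(\tau_k-1)\le e^{-\beta}\Delta(\tau_k)$. Both rescaled flows move by $o(1)$ in unit time, so $\Delta(\tau_k)\to0$.

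Translate time by $\tau_k$ and divide the graph by $\Delta(\tau_k)$. After rotations, we obtain in the limit a nonzero solution of $V_\tau=\mathcal LV$ with $|V|\le e^{\beta\tau}$ for all $\tau\in\mathbb R$. Expansion in eigenfunctions rules this out, since $\beta$ is not an eigenvalue. ∎

If case (a) of Theorem 3.1 holds with the embedded circle, then $\gamma_0\in\mathcal R$, by Schulze's uniqueness theorem for compact embedded tangent flows of multiplicity one [Sc]. So for each $\gamma_0\notin\mathcal R$ we can choose a singular point $\mathbf x=(x,T)$ and an integer $q$ as follows. After translating $\mathbf x$ to $(0,0)$ and dilating by $q$, the resulting *normalized flow* is defined on $[-2,0)$, and it either

- has an $\varepsilon_0(n,m)$-regular chain as in Theorem 3.1(b), or
- approaches $O(n)\Sigma$ and is $\varepsilon_\Sigma$-close to $\Sigma$, where $\Sigma$ belongs to a fixed countable list of closed shrinkers other than the embedded circle.

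In the first case we also record the parameter $u\in S^1$ of the first knuckle of the chain at time $-1$, and the limit $\ell$ of the length as $t\to0$.

We call $\gamma_0$ with these choices a *marked curve*. Its *type* consists of the discrete data: $q$, together with either $\Sigma$, or $m$ and the presence of tails. There are countably many types. We topologize the marked curves of each type by $(\gamma_0,\mathbf x)$ and, for chains, $(u,\ell)$. They form a separable metrizable space.

Fix a marked curve, with normalized flow $\gamma$. Consider two sequences of marked curves of the same type converging to it. Their normalized flows $\gamma_k',\gamma_k''$ converge smoothly to $\gamma$ on compact subintervals of $[-1,0)$. By nondegeneracy, their labeled knuckles and tips converge too.

On such intervals, write $\gamma_k''$ as the normal graph of $V_k$ over $\gamma_k'$. Call a Jacobi field *admissible* if it is a locally smooth limit of $V_k/h_k$, for some such sequences and some $h_k\to0$.

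**Lemma 5.2.** *In the chain case there is $C_0=C_0(n,m)$ such that every admissible $V$ satisfies, for all $r\in(0,1]$,*
$$\begin{aligned}d\,|V|&\le C_0(d/r)^{3/2}\|V(-r^2)\|_1&&\text{at knuckles with }d\le r/20,\\ \lambda(\xi)\,\big|V\cdot z/|z|\big|&\le C_0(\xi/r)^{3/2}\|V(-r^2)\|_1&&\text{at tips with }\xi\le r/20.\end{aligned}\tag{5.1}$$
*In the shrinker case there is $C_0=C_0(\Sigma)$ such that $\bar V=V/\sqrt{-t}$ satisfies*
$$\|\bar V(\tau)\|_\infty\le C_0e^{\beta(\tau-\tau_1)}\|\bar V(\tau_1)\|_\infty\qquad(\tau\ge\tau_1\ge0).\tag{5.2}$$

*Proof.* The hypotheses are preserved by dilation, so we may take $r=1$ and $\tau_1=0$. Then (5.2) follows from Lemma 5.1 and the maximum principle on $[0,1/\varepsilon_\Sigma]$.

For chains, let $N_k$ be the quantity of Section 4 for the pair $\gamma_k',\gamma_k''$. At knuckles, $\rho=d$ and $\liminf v/h_k\ge|V|$. At tips, $c/h_k$ converges to $(1+O(\varepsilon_0))\lambda\,V\cdot z/|z|$ by (3.1). By Proposition 4.1, it therefore suffices to prove
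$$\limsup_k N_k(\varepsilon_0,\tfrac1{10})/h_k\le C(n,m)\|V(-1)\|_1.\tag{5.3}$$

Lemma 2.1 and interior estimates at the scale $\rho$ give
$$\rho|V|+\rho^2|\nabla_sV|\le C\|V(-1)\|_1\qquad(d\le\tfrac1{10}).\tag{5.4}$$
To first order, a knuckle or tip is displaced tangentially by $O(\rho|\nabla_sV_k|)$. So smooth convergence and (5.4) prove (5.3) for all terms coming from a compact interval of negative times. This covers the fingers, since they leave the region $d\ge\varepsilon_0$ before time $0$.

It remains to treat the tails near time $0$. Let $D_k$ be the difference of corresponding tails, parametrized by radius, and let $I=[\varepsilon_0/4,1/4]$. We claim that
$$\int_I|D_k(r,t)|\,dr\le Ch_k\tag{5.5}$$
for $t$ near $0$, with some constant independent of $k$ and $t$. Given this, (F3) shows that $D_k/h_k$ converges uniformly on $[\varepsilon_0/2,1/10]$ up to time $0$. Its limit is bounded by (5.4), which completes (5.3).

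To prove (5.5), note that $\ell>0$ because there is a tail. Fix a small $\theta>0$ and a time $t_2\in(-\theta^2,0)$ at which $\gamma$ has length less than $\ell+\theta$. Join $\gamma_k'(t_2)$ to $\gamma_k''(t_2)$ by the graphs of $pV_k$, $0\le p\le1$. Flow the ramps of these curves, with height $b$ small depending on $k$.

Let $L_p(t)$ be their lengths. Their variation fields have $L^1$ norm at most $Ch_k$, so $|\partial_pL_p|\le Ch_k\max\kappa$. Apply Lemma 2.3 on the time interval where $L_p\ge\ell/2$, and integrate in $p$. This gives
$$\int_{t_2}^0\big|\max(L_p,\ell/2)-\max(L_0,\ell/2)\big|\,dt\le Ch_k.$$

The limit lengths of $\gamma_k'$ converge to $\ell$. So for large $k$ and small $b$, we have $L_0(t)\ge\ell-\theta$ for $t\le-h_k$. Since $L_p$ is nonincreasing, it follows that $L_p(t)\ge\ell-2\theta$ for all $p$ and all $t\le-C'h_k$, with $C'$ independent of $k$.

Now apply Lemma 2.3 with $M=1/\theta$. During $[t_2,-C'h_k]$, every point of every ramp moves by at most $21\theta$. Thus the arcs that initially approximate the tail between radii $\varepsilon_0/8$ and $1/2$ remain proper near the radii in $I$. If $\theta$ is small, (F4) at scale $\theta$ shows that they remain graphs of small slope there.

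The $p$-derivative of these graphs has $L^1$ norm at most $Ch_k$. Integrating in $p$ and letting $b\to0$ proves (5.5) for $t\le-C'h_k$. For later times it follows from the uniform bound on the speed of the two tails. ∎

In the next statement, $\|\cdot\|$ is the supremum norm.

**Proposition 5.3.** *For each marked curve there are a space $W$ of smooth normal fields along $\gamma_0$ with $2n-1\le\dim W<\infty$, a neighborhood $\mathcal U$ among marked curves of the same type, and a constant $C$, such that*
$$\|w\|\le C\big(\|\gamma_0''-\gamma_0'-w\|+|\mathbf x''-\mathbf x'|\big)\tag{5.6}$$
*for any two members of $\mathcal U$ and every $w\in W$.*

*Proof.* We first find a time, and a space $W'$ of normal fields at that time with $\dim W'\geq 2n-1$, whose nonzero elements evolve to violate (5.1) or (5.2).

*Shrinkers.* Transplant the positive eigenspace of $\mathcal L$ to $\bar\gamma(\tau_1)$. It has dimension at least $3n-3\ge2n-1$. Suppose that, for a sequence $\tau_1\to\infty$, it contains a field of norm one whose evolution satisfies (5.2) from time $\tau_1$. The limit is a nonzero solution of $V_\tau=\mathcal LV$ in the positive eigenspace that grows at most like $e^{\beta\tau}$. This is impossible, so we may take this space as $W'$ for large $\tau_1$.

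*Chains.* Dilate by $1/r$, with $r$ small. Let $x$ be the coordinate along the approximating line, and fix a nonzero bump function $\chi(x)\ge0$. At time $-1$ consider the fields
$$a_0H+\sum_{i=1}^m\chi(x)\,a_i^\perp\,\mathbf 1_{\text{sheet }i},$$
where $a_0\in\mathbb R$ and $a_1,\dots,a_m$ are orthogonal to the line. There are $m(n-1)+1\ge2n-1$ parameters.

Suppose that, along a sequence $r\to0$, one such field with $\sum_{i=0}^m|a_i|=1$ evolves to satisfy (5.1) at that scale. The evolutions $V$ are bounded in $L^1$. So on sheet $i$ they subconverge to the heat evolution of $\chi\lim a_i$, given by convolution with the heat kernel. The first line of (5.1) makes this limit vanish at $(0,0)$. Hence $a_i\to0$ for $i\ge1$, and $|a_0|\to1$.

By Lemma 2.1, $\|V-a_0H\|_1\to0$ uniformly in time. By (R2) and interior estimates, $\lambda|V-a_0H|\to0$ at the tips. Thus $\lambda\,|V\cdot z/|z||\to1$ at every tip. This contradicts the second line of (5.1) at a sufficiently small fixed radius. So for small $r$ these fields form the required space $W'$. The argument also shows that the parameters are independent.

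In both cases, the continuous normal fields at the chosen time whose evolutions satisfy the relevant inequality form a closed cone in $C^0$. This cone meets $W'$ only at $0$, and the same is true for nearby subspaces of the same dimension. By Lemma 2.1, one such subspace is the evolution of a space $W$ of smooth initial fields of that dimension. By Lemma 5.2, no nonzero element of $W$ generates an admissible field.

Suppose that (5.6) fails for every $\mathcal U$ and $C$. Then there are pairs of marked curves converging to the given one, and numbers $h_k\to0$, such that
$$(\gamma_{0,k}''-\gamma_{0,k}')/h_k\to w\in W\setminus\{0\}\ \text{ uniformly},\qquad|\mathbf x_k''-\mathbf x_k'|=o(h_k).$$
Flow the linear interpolations of the two initial curves. They converge smoothly to the flow of $\gamma_0$ before its singular time. Their normal variation fields, divided by $h_k$, converge to the Jacobi field generated by $w$, smoothly after the initial time. The two normalizations differ by a spacetime translation of size $o(h_k)$. So this Jacobi field is admissible, a contradiction. ∎

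## 6. Proofs of the main results

*Proof of Theorem A.* **Openness.** Let $\gamma_0\in\mathcal R$. The circle has entropy $\sqrt{2\pi/e}<2$ in the sense of [CM]. So at some time the flow has entropy less than $2$ and total curvature less than $4\pi$. The same holds at that time for all nearby flows, and both quantities are nonincreasing.

The entropy bound excludes chains, which have Gaussian density at least $2$. The total curvature bound excludes all closed shrinkers except the embedded circle. By Theorem 3.1 and [Sc], the nearby curves lie in $\mathcal R$. Openness for families follows because $P$ is compact.

**Density.** We use a dimension count, as in Székelyhidi's work on cylindrical singularities (see [DHS, §2]). By separability, countably many neighborhoods $\mathcal U$ from Proposition 5.3 cover all marked curves. We may assume that $\mathbf x$ is bounded on each of them.

For each $\mathcal U$, let $Z\subset\mathcal I$ be the closure of its set of initial curves. These countably many closed sets cover $\mathcal I\setminus\mathcal R$. Assign to each curve in $Z$ a limit $\mathbf x$ of the singular points of approximating members of $\mathcal U$. Then (5.6) holds for all pairs in $Z$.

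Let $\Phi:P\to\mathcal I$ be a smooth family. If $w',w''\in W$, and both $\Phi(p')+w'$ and $\Phi(p'')+w''$ lie in $Z$, then (5.6) gives
$$\|w''-w'\|\le C\big(\operatorname{dist}(p',p'')+|\mathbf x''-\mathbf x'|\big).$$
So the set of $w\in W$ for which $\Phi+w$ meets $Z$ is a Lipschitz image of a subset of $P\times\mathbb R^{n+1}$. Its Hausdorff dimension is at most
$$\dim P+n+1\le2n-2<\dim W .$$
Hence there are arbitrarily small $w$ for which $\Phi+w$ avoids $Z$.

The families avoiding $Z$ are therefore open and dense. By Baire's theorem, the families avoiding every $Z$ are dense, and these have image in $\mathcal R$. Taking $P$ to be a point gives the first assertion. ∎

*Proof of Corollary B.* Embedded curves in $\mathcal R$ are dense by Theorem A. Let $\gamma_0$ be one, and choose $t_1<T$ at which its flow has entropy less than $2$. Nearby flows are embedded after $t_1$, since a double point has Gaussian density at least $2$. They are also embedded on a fixed initial interval $[0,t_0]$, and on $[0,t_1]$ they have no double points with nearby parameters.

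It remains to consider a compact set of triples $(u,u',t)$ with $u\ne u'$ and $t_0\le t\le t_1$. Let $\gamma^w$ be the flow of $\gamma_0+w$. By Lemma 2.1 and compactness, there is a finite-dimensional space of fields $w$ for which
$$(w,u,u',t)\mapsto\gamma^w(u,t)-\gamma^w(u',t)$$
is a submersion near this set when $w$ is small. Since $n>3$, Sard's theorem shows that for almost every small $w$ this map has no zeros there. This proves density. Openness follows from the entropy argument above and the stability of embeddedness on $[0,t_1]$. ∎

## References

- [AL] U. Abresch, J. Langer, *The normalized curve shortening flow and homothetic solutions*, J. Differential Geom. 23 (1986).
- [Al] S. Altschuler, *Singularities of the curve shrinking flow for space curves*, J. Differential Geom. 34 (1991).
- [AG] S. Altschuler, M. Grayson, *Shortening space curves and flow through singularities*, J. Differential Geom. 35 (1992).
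- [An1] S. Angenent, *The zero set of a solution of a parabolic equation*, J. Reine Angew. Math. 390 (1988).
- [An2] S. Angenent, *On the formation of singularities in the curve shortening flow*, J. Differential Geom. 33 (1991).
- [ASS] S. Angenent, N. Sesum, Q. Sun, *No hairs form under planar curve shortening flow*, arXiv:2612.11679.
- [BK] R. Bamler, B. Kleiner, *On the multiplicity one conjecture for mean curvature flows of surfaces*, arXiv:2312.02106.
- [BLT] T. Bourni, M. Langford, G. Tinaglia, *Convex ancient solutions to curve shortening flow*, Calc. Var. PDE 59 (2020).
- [CCMS] O. Chodosh, K. Choi, C. Mantoulidis, F. Schulze, *Mean curvature flow with generic initial data*, arXiv:2003.14344.
- [CCS] O. Chodosh, K. Choi, F. Schulze, *Mean curvature flow with generic initial data II*, arXiv:2302.08409.
- [CSSZ1] K. Choi, D.-H. Seo, W.-B. Su, K.-W. Zhao, *Uniqueness of tangent flows at infinity for finite-entropy shortening curves*, arXiv:2405.10664.
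- [CSSZ2] K. Choi, D.-H. Seo, W.-B. Su, K.-W. Zhao, *Classification of ancient finite-entropy curve shortening flows*, arXiv:2603.09112.
- [CM] T. Colding, W. Minicozzi, *Generic mean curvature flow I: generic singularities*, Ann. of Math. 175 (2012).
- [DHS] J. Daniels-Holgate, O. Hershkovits, G. Székelyhidi, *Generic mean curvature flow has finitely many singularities*, arXiv:2610.12763.
- [Ec] K. Ecker, *Regularity Theory for Mean Curvature Flow*, Birkhäuser, 2004.
- [FGT] C. Foias, C. Guillopé, R. Temam, *New a priori estimates for Navier–Stokes equations in dimension 3*, Comm. PDE 6 (1981).
- [GH] M. Gage, R. Hamilton, *The heat equation shrinking convex plane curves*, J. Differential Geom. 23 (1986).
- [Gr] M. Grayson, *The heat equation shrinks embedded plane curves to round points*, J. Differential Geom. 26 (1987).
- [Hu] G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Differential Geom. 31 (1990).
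- [INS] T. Ilmanen, A. Neves, F. Schulze, *On short time existence for the planar network flow*, J. Differential Geom. 111 (2019).
- [LM] J.-L. Lions, B. Malgrange, *Sur l'unicité rétrograde dans les problèmes mixtes paraboliques*, Math. Scand. 8 (1960).
- [Li] F. Litzinger, *Singularities of low entropy high codimension curve shortening flow*, arXiv:2304.02487.
- [Pe] G. Perelman, *Finite extinction time for the solutions to the Ricci flow on certain three-manifolds*, arXiv:math/0307245.
- [Sc] F. Schulze, *Uniqueness of compact tangent flows in mean curvature flow*, J. Reine Angew. Math. 690 (2014).
- [Su] Q. Sun, *Singularities of curve shortening flow with convex projections*, arXiv:2510.14863.
- [Wh] B. White, *A local regularity theorem for mean curvature flow*, Ann. of Math. 161 (2005).
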